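\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}{\mathfrak}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Quadratic and cubic diagonal equations]{Systems of quadratic and cubic diagonal equations beyond the square root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for every highly non-singular system of $r_3\ge2$ cubic and $r_2\ge2$ quadratic diagonal equations in $s\ge 6r_3+4r_2$ variables. No relation between $r_2$ and $r_3$ is assumed, and the number of variables is one fewer than square root cancellation would permit.
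\end{abstract}
\maketitle

\section{Introduction}
Let $N(P)$ be the number of solutions $\mathbf x\in\Z^s\cap[-P,P]^s$ of the system
\begin{equation}\label{sys}
\sum_{j=1}^s c^{(k)}_{i,j}x_j^k=0\qquad(1\le i\le r_k,\ k\in\{2,3\}).
\end{equation}
Throughout, the integral matrices $C^{(k)}=(c^{(k)}_{i,j})$ are \emph{highly non-singular}: any $r_k$ columns of $C^{(k)}$ are linearly independent. Write $K=3r_3+2r_2$. The expected order of $N(P)$ is $P^{s-K}$, while square root cancellation in all the Weyl sums leaves an error of size $P^{s/2}$. The usual limit of the circle method is therefore $s\ge 2K+1$.

Wooley \cite{W15} reached this limit for $r_2=r_3=1$. Brandes and Parsell \cite{BP} obtained an asymptotic formula for $s>\frac{20}3r_3+4r_2$ when $r_2\ge r_3$, and for $s>8r_3+\frac83r_2$ when $r_3\ge r_2$. Using the complification method of Br\"udern and Wooley \cite{BW1,BW2}, Brandes \cite{Br} showed that $s>6r_3+\frac{14}3r_2$ suffices when $r_3\ge 2r_2$, and Brandes and Wooley \cite{BrW} reached $2K+1$ when $r_2\ge3r_3$. Very recently Wooley \cite{W26} found the sharp tenth moment of the relevant Weyl sum, and remarked that it should improve the results of \cite{Br}. Indeed, inserting it into \cite{BP} and \cite{Br} leads to $2K+1$ when $r_2\ge r_3$ or $r_3\ge 2r_2$. We go past this limit, with no condition on the ratio $r_3/r_2$.

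\begin{thm}\label{main}
Let $r_2,r_3\ge2$ and $s\ge 6r_3+4r_2$. Then
\[
N(P)=(c+o(1))P^{s-3r_3-2r_2},
\]
where $c\ge0$ is the product of the local densities. In particular, $c>0$ if \eqref{sys} has non-singular solutions over $\R$ and over every $\mathbb Q_p$.
\end{thm}

For two quadratic and four cubic equations, for example, we need $32$ variables where \cite{Br} needs $34$. Along the way we obtain two results for all $r_2$ and $r_3$. The second is the main conjecture for the associated mean values, proved in \cite{BrW} for $r_2\ge3r_3$.

\begin{thm}\label{power}
Let $r_2,r_3\ge1$ and $s>6r_3+4r_2$. Then $N(P)=(c+O(P^{-\delta}))P^{s-K}$ for some $\delta>0$.
\end{thm}

\begin{thm}\label{mv}
Let $r_2,r_3\ge1$ and $s\ge\max(r_2,r_3)$. The system obtained from \eqref{sys} by replacing $x_j^k$ with $x_j^k-y_j^k$ has $O(P^\eps(P^s+P^{2s-K}))$ integral solutions in $[-P,P]^{2s}$.
\end{thm}

These two theorems are fairly direct consequences of the methods of \cite{BP,Br,W26}. The main work is the case $s=2K$ of Theorem \ref{main}, where cancellation must be found inside the minor arc integral. In \S\ref{large} we show that intermediate values of the Weyl sums contribute negligibly, because the sets on which they occur have little additive structure. In \S\ref{small} we bound the contribution of the small values without losing a factor $P^\eps$, so that any cancellation at all suffices. This cancellation is found in \S\ref{unif} by means of the Host--Kra structure theorem.

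The last step gives no rate of convergence, so we do not reach $s<2K$. It also needs two equations of each degree. Some such restriction is natural: when $r_2=r_3=1$ and $s=10$, linear spaces of solutions can contribute as much as the expected main term. We leave open the other cases with $s=2K$ and $\min(r_2,r_3)=1$.

\medskip
We put $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. Compact groups carry their Haar probability measure, and $\oint$ denotes integration over the whole of the torus in question. Statements involving $\eps$ hold for each $\eps>0$, and $\delta$ is a positive constant that may change from line to line. The parameter $P$ is a large integer, and implied constants may depend on the system and on $\eps$. Finally, $r=\max(r_2,r_3)$ and $l=\min(r_2,r_3)\ge1$.

\section{Auxiliary mean values}
For $\theta=(\theta_3,\theta_2)\in\T^2$ and $\alpha=(\alpha_{k,i})\in\T^{r_3+r_2}$ put
\[
f(\theta)=\sum_{|x|\le P}e(\theta_3x^3+\theta_2x^2),\qquad \phi=P^{-1/2}f,\qquad \gamma_{k,j}=\sum_{i=1}^{r_k}c^{(k)}_{i,j}\alpha_{k,i}.
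\]
We write $\gamma_j=(\gamma_{3,j},\gamma_{2,j})$, $f_j=f(\gamma_j)$, $\phi_j=\phi(\gamma_j)$ and so on. Thus $N(P)=\oint f_1\cdots f_s$.

Two devices will be used repeatedly. First, non-singular integral substitutions preserve Haar measure. So, however the columns are ordered, we may assume when estimating an integral that
\begin{equation}\label{normal}
\gamma_{k,j}=D_k\alpha_{k,j}\qquad(1\le j\le r_k)
\end{equation}
with non-zero integers $D_k$. Second, if $w_1,\dots,w_n\ge0$ have sum $W$, then
\begin{equation}\label{cyc}
\prod_{j\le n}|a_j|^{W/n}=\prod_\pi\Big(\prod_{j\le n}|a_{\pi(j)}|^{w_j}\Big)^{1/n},
\end{equation}
where $\pi$ runs over the $n$ cyclic shifts.

From Wooley's paucity theorem \cite{W96}, the equations $\sum_{i\le3}(x_i^k-y_i^k)=0$ $(k=2,3)$ have $O(P^3)$ solutions in $[1,P]^6$. By the triangle inequality,
\begin{equation}\label{six}
\oint|\phi|^6\ll1.
\end{equation}
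For even $w$, let $c_w(n)\ge0$ be the Fourier coefficient of $|\phi|^w$ at $n=(n_3,n_2)$.

\begin{lem}\label{coef}
For $n\ne0$ we have $c_2(n)\le4/P$ and $c_4(n)\ll P^{\eps-1}$.
\end{lem}
\begin{proof}
If $(x^3-y^3,x^2-y^2)=n\neq0$, then $h=x-y$ is non-zero and
\begin{equation}\label{quartic}
h^4-4n_3h+3n_2^2=0,\qquad x+y=n_2/h.
\end{equation}
This gives the first bound. Next let $n_k=x_1^k+x_2^k-y_1^k-y_2^k$ and $h=x_1+x_2-y_1-y_2$. Then
\[
12\prod_{i,j\le 2}(x_i-y_j)=h^4-4n_3h+3n_2^2.
\]
By the first bound, $O(P)$ solutions make the product vanish. For the others, each of the $O(P)$ values of $h$ leaves $O(P^\eps)$ choices for the differences $x_i-y_j$, and these fix the solution up to a common shift. A shift by $t$ adds $(3n_2t+3ht^2,2ht)$ to $n$. As $(h,n_2)\ne(0,0)$, only $t=0$ preserves $n$.
\end{proof}

We shall compare $|\phi|^2$ with a function of the kind used in \cite{W26}, namely
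\begin{align*}
R(\theta)&=\sum_{|z|\le2P}\Big|\frac1P\sum_{h=1}^Pe\big(h(3z^2\theta_3+2z\theta_2)\big)\Big|^2\\
&=\sum_{|z|\le 2P}\sum_{|h|<P}\frac{P-|h|}{P^2}e(3hz^2\theta_3+2hz\theta_2).
\end{align*}
Note that $1\le R\le5P$, and that the terms with $hz=0$ contribute $O(1)$.

\begin{lem}\label{Rmom}
Uniformly in any variable not integrated, we have
\[
\int_\T R^2\,d\theta_2\ll P^\eps,\qquad\int_\T R^3\,d\theta_3\ll P^\eps,\qquad\int_{\T^2}R^5\,d\theta\ll P^\eps.
\]
\end{lem}
\begin{proof}
The first bound follows from the divisor estimate.

For the second, we must show that $h_1z_1^2+h_2z_2^2+h_3z_3^2=0$ has $O(P^{3+\eps})$ solutions of size $O(P)$. The divisor estimate handles those with a zero coordinate. Le Boudec \cite[Theorem 1]{LB} showed that $O(B\log B)$ solutions have $\mathbf h,\mathbf z$ primitive, no zero coordinate, and $|\mathbf h|^2|\mathbf z|\le B$. So $O(P^\eps H^2Z)$ such solutions have $|\mathbf h|\asymp H$ and $|\mathbf z|\asymp Z$. Each has $O(P^2/(HZ))$ multiples $(a\mathbf h,b\mathbf z)$ in range, and dyadic summation gives the claim.

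By \cite[Lemma 2.1]{W26} with $k=3$ and $s=6$, the system $\sum_{i\le6}h_iz_i^j=0$ $(j=0,1,2)$ has $O(X^{6+\eps})$ solutions with $|h_i|\le X/2$ and $1\le z_i\le X$. Given a solution of $\sum_{i\le5}h_iz_i^j=0$ $(j=1,2)$ with $|h_i|<P$ and $|z_i|\le2P$, put $z_6=0$ and $h_6=-h_1-\dots-h_5$, and add any integer in $(2P,3P]$ to all the $z_i$. This produces $P$ solutions of the former system with $X=10P$, each determining the original one. Hence the latter system has $O(P^{5+\eps})$ solutions, which is the third bound.
\end{proof}

For $\nu\ge0$, let $\fr e_\nu\subseteq\T^2$ be the set where $R\le P^{-\nu}|\phi|^2$ or $R\ge P^\nu|\phi|^2$. The next lemma is a level set version of the shifting argument of \cite{W15,W26}. Since $\fr e_0=\T^2$, it contains Wooley's bound $\oint|\phi|^{10}\ll P^\eps$.

\begin{lem}\label{ten}
We have $\int_{\fr e_\nu}|\phi|^{10}\ll P^{\eps-\nu}$.
\end{lem}
\begin{proof}
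Where $R\ge P^\nu|\phi|^2$ we use Lemma \ref{Rmom}. For the rest, by a dyadic dissection it suffices to show that $E=\{|\phi|\ge V,\ R\le Y\}$ satisfies
\begin{equation}\label{level}
\meas E\ll P^\eps YV^{-12}.
\end{equation}
For $\xi\in\T^3$ let $F(\xi)$ be the maximum of $|\sum_{x\in I}e(\xi_3x^3+\xi_2x^2+\xi_1x)|$ over intervals $I\subseteq[-2P,2P]$. The cubic case of Vinogradov's mean value theorem \cite{W16} and completion of the sum give $\oint F^{12}\ll P^{6+\eps}$. The substitution $x\mapsto x+z$ induces the measure-preserving action
\[
U_z\xi=(\xi_3,\ \xi_2+3z\xi_3,\ \xi_1+2z\xi_2+3z^2\xi_3)\qquad(z\in\Z).
\]
Let $E'=E\times[-\frac1{4P},\frac1{4P}]$. By partial summation, $F\gg VP^{1/2}$ on $U_zE'$ whenever $|z|\le P$. If $\xi=(\theta,t)$ and $U_y\xi$ both lie in $E'$, then $\|3y^2\theta_3+2y\theta_2\|\le1/(2P)$. This holds for at most $3R(\theta)\le3Y$ integers $|y|\le2P$. Hence no point lies in more than $3Y$ of the sets $U_zE'$ with $|z|\le P$. Their union has measure $\gg Y^{-1}\meas E$, and \eqref{level} follows.
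\end{proof}

\section{Complification}
We recast the argument of \cite{BW1} and \cite[\S\S2--3]{Br} as a bound for an operator norm.

\begin{lem}\label{op}
Let $m\ge1$, and let $L_0,L_\infty,L_1,\dots,L_{2m}$ be integral linear forms on $\T^{m+1}$, any $m+1$ of them independent. Let $w_j=4$ for $j\le m$ and $w_j=2$ for $j>m$. Then, uniformly in $\theta^{(j)}\in\T^2$ and $A,B\in L^2(\T)$,
\[
\oint A(L_0)B(L_\infty)\prod_{j=1}^{2m}\big|\phi\big(\theta^{(j)}+(L_j,0)\big)\big|^{w_j}\ll P^\eps\|A\|_2\|B\|_2.
\]
\end{lem}
\begin{proof}
Put $g(t)=\phi(t,0)$ and $W=\prod_j|g(L_j)|^{w_j}$. The Fourier coefficients of $W$ majorise those of the product in the lemma. So it suffices to bound the norm of the operator $T$ defined by $\int_\T(TA)B=\oint A(L_0)B(L_\infty)W$. In the Fourier basis, $T$ has non-negative entries, finitely many of them non-zero.

Let $\mathcal F$ be the set of non-negative trigonometric polynomials with non-negative coefficients. Both $T$ and $T^*$ preserve $\mathcal F$. For $F\in\mathcal F$ put $\ell(F)=\widehat F(0)+F(0)/P$. Let $I(n;p,q)$ stand for any integral
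\[
\int_{\T^n}F(M_0)\prod_{j=1}^p|g(M_j)|^4\prod_{j=p+1}^{p+q}|g(M_j)|^2
\]
in which any $n$ of the integral forms $M_j$ are independent. We claim that for $q\le n$, uniformly in $F$,
\begin{equation}\label{claim}
I(n;n-1,q)\ll P^\eps\ell(F)\quad(n\ge1),\qquad I(n;n,q)\ll P^{1+\eps}\ell(F)\quad(n\ge0).
\end{equation}

We have $|g|^2\le3+b_2$ and $|g|^4\le O(P^{1+\eps})+b_4$, where all Fourier coefficients of $b_2$ and $b_4$ are $O(P^{\eps-1})$. Indeed, we may take $b_2=|g|^2-\int|g|^2$, by the divisor estimate. For $b_4$ we take the restriction of $|g|^4$ to the major arcs $\fr M$ of height $P^{3/4}$, since $g\ll P^{1/4+\eps}$ off $\fr M$ and $\int_{\fr M}|g|^4\ll P^{\eps-1}$ (see \cite[\S2]{Br}). If $Q$ is a trigonometric polynomial with non-negative coefficients, and $H\cong\T^{n-1}$ is the identity component of $\ker M_j$, then
\begin{equation}\label{drop}
\oint b_w(M_j)Q\ll P^{\eps-1}\sum_{k\in\Z}\widehat Q(kM_j),\qquad \sum_{k\in\Z}\widehat Q(kM_j)\le\int_HQ.
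\end{equation}
On $H$, any $n-1$ of the remaining forms are independent. Hence
\begin{align*}
I(n;n-1,q)&\ll I(n;n-1,q-1)+P^{\eps-1}I(n-1;n-1,q-1)\qquad(q\ge1),\\
I(n;n,q)&\ll P^{1+\eps}I(n;n-1,q)+P^{\eps-1}I(n-1;n-1,q).
\end{align*}
If $q=n$, we bound one factor $|g|^2$ in the last integral by $O(P)$. Since $I(0;0,0)=F(0)$, and $I(n;n-1,0)\ll P^\eps\widehat F(0)$ by Hua's lemma, \eqref{claim} follows by induction.

Now $\widehat{TF}(0)=I(m+1;m,m)$, and $TF(0)\le I(m;m,m)$ by the second inequality in \eqref{drop}. So $\ell(TF)\le\Lambda\ell(F)$ on $\mathcal F$ with $\Lambda\ll P^\eps$, and the same holds for $T^*$ by symmetry. Take for $F$ a multiple of a Fej\'er kernel with $\widehat F\ge1$ at all frequencies occurring in $T$. For every $k$,
\[
\|T\|^{2k}\le\operatorname{tr}(T^*T)^k\le\big((T^*T)^kF\big)(0)\le P\Lambda^{2k}\ell(F).
\]
Letting $k\to\infty$ gives $\|T\|\le\Lambda$.
\end{proof}

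\begin{prop}\label{weights}
There are $w_1,\dots,w_K\ge0$ with sum $2K$ such that, for any $K$ columns in any order and any measurable $\fr b\subseteq\T^2$,
\[
\oint1_{\fr b}(\gamma_1)\prod_{j\le K}|\phi_j|^{w_j}\ll P^\eps\Big(\int_{\fr b}|\phi|^{10}\Big)^{1/2}.
\]
\end{prop}
\begin{proof}
Assume \eqref{normal}. Weights not specified are zero. If $r_2\ge r_3$, take $w_j=10$ for $j\le r_3$ and $w_j=4$ for $r_3<j\le r_2$, as in \cite{BP}. By Hua's lemma, integration over the $\alpha_{2,j}$ with $j>r_3$ gives $O(P^\eps)$. What remains is a product of tenth moments.

If $m=r_3-r_2>0$, take $w_j=10$ for $j<l$ and $w_l=w_{l+1}=5$, followed by $m$ weights $4$ and $m$ weights $2$. Integrate first over $\alpha_{3,l},\dots,\alpha_{3,r}$. These variables do not occur in the first $l-1$ columns, and Lemma \ref{op} applies to the others by high non-singularity. It gives the bound
\[
P^\eps\prod_{j\in\{l,l+1\}}\Big(\int_\T|\phi(t,\gamma_{2,j})|^{10}\,dt\Big)^{1/2},
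\]
with $1_{\fr b}$ inserted in the first integral if $l=1$. Both $\gamma_{2,l}$ and $\gamma_{2,l+1}$ involve $\alpha_{2,l}$. We integrate over this variable using Cauchy's inequality, and again only tenth moments remain.
\end{proof}

By \eqref{cyc} and H\"older's inequality, any $2K$ columns therefore satisfy
\begin{equation}\label{crit}
\oint1_{\fr b}(\gamma_1)\prod_{j\le2K}|\phi_j|\ll P^\eps\Big(\int_{\fr b}|\phi|^{10}\Big)^{1/(4K)}\ll P^\eps.
\end{equation}
In the same way $\oint\prod_{j\le K}|\phi_j|^2\ll P^\eps$, which is Theorem \ref{mv} for $s=K$. The case $s>K$ follows by trivial estimates. If $s<K$, extend the matrices to highly non-singular ones with $K$ columns, and count only solutions with $x_j=y_j$ for $j>s$. This proves Theorem \ref{mv}.

\section{Intermediate values}\label{large}
From now on $r\ge2$. Define a subgroup $G\subseteq\T^2$ and an exponent $\kappa$ by
\[
(G,\kappa)=\begin{cases}(\{0\}\times\T,\ 2)&\text{if }r_2>r_3,\\ (\T\times\{0\},\ 3)&\text{if }r_3>r_2,\\ (\T^2,\ 5)&\text{if }r_2=r_3.\end{cases}
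\]
Put $\kappa_j=5$ for $j\le l$ and $\kappa_j=\kappa$ for $l<j\le r$. Then $\kappa_r=\kappa$ and $\sum\kappa_j=K$. By \eqref{normal} and Lemma \ref{Rmom}, any $n\le r$ columns satisfy
\begin{equation}\label{basic}
\meas\{\alpha:R_j\ge Y_j\ (j\le n)\}\ll P^\eps\prod_{j\le n}Y_j^{-\kappa_j}.
\end{equation}
We shall show that one further column gives a saving. For $1\le Y\le5P$ put $\lambda(Y)=(1/Y+Y/P)^{1/32}$.

\begin{lem}\label{energy}
Let $\theta\in\T^2$, and let $E=\{t\in G:R(\theta+t)\ge Y\}$ have measure $\mu=\mu(\theta)$ in $G$. Then
\[
\sum_{n\in\widehat G}|\widehat{1_E}(n)|^3\ll P^\eps\lambda(Y)Y^{-\kappa}\mu.
\]
\end{lem}
\begin{proof}
We may suppose $\mu>0$. Let $a=\mu^{-1}1_E$ and $b=|\widehat a|$, so that $b\le1$ and $\sum b^2=1/\mu$. Let $\psi(t)=\int_Ga(t+t')a(t')\,dt'$, a probability density with $\widehat\psi=b^2$. Write $v(z)\in\widehat G$ for the restriction to $G$ of the frequency $(3z^2,2z)$. Since $1_E\le R(\theta+\cdot)/Y$, we have
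\begin{equation}\label{b10}
\mu\sum b^{10}=\int_Ea*\psi*\psi*\psi*\psi\ll Y^{-1}(1+S/P),
\end{equation}
where $S=\sum_{0<|h|<P}\sum_{0<|z|\le2P}b(hv(z))^8$. We claim that
\begin{equation}\label{S}
S\ll P^{1+\eps}\big(1+(P\mu)^{-1/(\kappa-1)}\big).
\end{equation}
For $\kappa=2$ this is immediate from the divisor estimate.

Otherwise, discard the terms with $b\le1/P$ and dissect dyadically. We find $\tau\le1$, $Z\ge1$ and $H\le 2P$ values of $h$ such that $S\ll1+P^\eps HZ\tau^8$. Each of these $h$ comes with a set $\mathcal Z_h$ of between $Z$ and $2Z$ integers $z$ for which $b(hv(z))\ge\tau$. Put
\[
\Theta(t)=\sum_h\Big|\sum_{z\in\mathcal Z_h}e(hv(z)\cdot t)\Big|^2.
\]
By Cauchy's inequality, $\int\Theta\psi\ge\sum_h\big(\sum_{z\in\mathcal Z_h}b(hv(z))^2\big)^2\ge HZ^2\tau^4$.

Let $\kappa=3$. The frequencies of $\Theta$ are $3h(z_1^2-z_2^2)$, and each non-zero value occurs $O(P^\eps)$ times. Hence $HZ^2\tau^4\ll HZ+P^\eps/\mu$. So either $Z\tau^4\ll1$ or $(HZ\tau^2)^2\ll P^{1+\eps}/\mu$, and \eqref{S} holds in both cases.

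Let $\kappa=5$. With $u=z_1-z_2$ and $y=z_1+z_2$, and primes marking a second copy of the variables, the frequencies of $\Theta^2$ are
\[
n=\big(3(huy+h'u'y'),\ 2(hu+h'u')\big).
\]
There are $O(H^2Z^3)$ terms with $uu'(y-y')=0$. For the others, $n$ and $y'$ determine the non-zero integer $hu(y-y')=n_3/3-y'n_2/2$. This leaves $O(P^\eps)$ choices for $h,u,y$, and then $O(P^\eps)$ for $h',u'$. Therefore
\[
H^2Z^4\tau^8\le\int\Theta^2\psi\ll H^2Z^3+P^{1+\eps}/\mu.
\]
So either $Z\tau^8\ll1$ or $(HZ\tau^2)^4\ll P^{3+\eps}/\mu$, and \eqref{S} holds again.

By H\"older's inequality, \eqref{b10} and \eqref{S},
\[
\mu^{-1}\sum|\widehat{1_E}|^3=\mu^2\sum b^3\le\mu\Big(\mu\sum b^{10}\Big)^{1/8}\ll P^\eps\mu\Big(\frac{1+(P\mu)^{-1/(\kappa-1)}}Y\Big)^{1/8}.
\]
The right hand side increases with $\mu$, and $\mu\ll P^\eps Y^{-\kappa}$ by Lemma \ref{Rmom}. At $\mu=Y^{-\kappa}$ the last bracket equals $1/Y+(Y/P)^{1/(\kappa-1)}$, and the lemma follows.
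\end{proof}

\begin{lem}\label{extra}
Any $r+1$ columns satisfy
\[
\meas\{\alpha:R_j\ge Y\ (j\le r+1)\}\ll P^\eps\lambda(Y)Y^{-K}.
\]
\end{lem}
\begin{proof}
Assume \eqref{normal}, and let $\chi_j$ be the indicator function of $R_j\ge Y$. Translate the coordinates of $\alpha$ with second index $r-1$ and $r$ by $t\in G$ and $t'\in G$, respectively. This fixes $\gamma_1,\dots,\gamma_{r-2}$. In each coordinate of $G$, it moves $\gamma_{r-1},\gamma_r,\gamma_{r+1}$ by three pairwise independent linear forms in $t,t'$.

The mean of $\chi_{r-1}\chi_r\chi_{r+1}$ over $t,t'$ is thus a sum of products of three Fourier coefficients, in which any one frequency determines the other two. By $|xyz|\le|x|^3+|y|^3+|z|^3$ and Lemma \ref{energy}, this mean is
\[
\ll P^\eps\lambda(Y)Y^{-\kappa}\big(\mu(\gamma_{r-1})+\mu(\gamma_r)+\mu(\gamma_{r+1})\big).
\]
Here $\mu(\gamma_j)$ is the mean of $\chi_j$ over $t,t'$. So it remains to note that, by \eqref{basic},
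\[
\oint\chi_1\cdots\chi_{r-2}\,\mu(\gamma_j)=\oint\chi_1\cdots\chi_{r-2}\chi_j\ll P^\eps Y^{\kappa-K}.\qedhere
\]
\end{proof}

Fix $0<\eta<1/4$. Let $\fr K$ be the set of $\alpha$ with $|\phi_j|\le P^\eta$ for all $j\le2K$, and $\fr L$ the set with $|f_j|\ge P^{1-\eta}$ for all $j\le 2K$.

\begin{prop}\label{mid}
The integral of $\prod_{j\le2K}|\phi_j|$ over the complement of $\fr K\cup\fr L$ is $O(P^{-\delta})$, where $\delta=\delta(\eta)>0$.
\end{prop}
\begin{proof}
Let $0<\nu\le\eta$. By \eqref{crit} and Lemma \ref{ten}, the points with some $\gamma_j\in\fr e_\nu$ contribute $O(P^{\eps-\nu/(4K)})$. At the remaining points outside $\fr K\cup\fr L$ we have
\[
\prod|\phi_j|\le P^{K\nu}\prod R_j^{1/2},\qquad\max R_j\ge P^\eta,\qquad\min R_j\le P^{1-\eta}.
\]
Split these points into $O(P^\eps)$ sets on which $Y_j\le R_j<2Y_j$. Consider one set, and relabel so that $Y_1\ge\dots\ge Y_{2K}\ge1$. Put $\rho=Y_1/Y_{2K}$, and let $J$ be the integral of $\prod R_j^{1/2}$ over the set. From \eqref{basic} and $\sum\kappa_j=K$,
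\[
J\ll P^\eps\prod_{j\le r}(Y_j/Y_r)^{1/2-\kappa_j}\prod_{j>r}(Y_j/Y_r)^{1/2}\le P^\eps\rho^{-1/2}.
\]
From Lemma \ref{extra},
\[
J\ll P^\eps\rho^K\lambda(Y_{2K})\ll P^{\eps-\eta/32}\rho^{K+1}.
\]
Together these give $J\ll P^{-\delta_1}$ with $\delta_1>0$ independent of $\nu$. We now take $\nu=\min(\eta,\delta_1/(2K))$.
\end{proof}

\section{Small values}\label{small}
In this section and the next, $l\ge2$ and $s=2K$. Write $\Delta_h\Psi(\theta)=\Psi(\theta+h)\overline{\Psi(\theta)}$, and $\Delta_{\mathbf h}=\Delta_{h_1}\cdots\Delta_{h_m}$ for $\mathbf h=(h_1,\dots,h_m)$. For bounded $\Psi$ on $\T^2$ we use the Gowers norms and the largest Fourier coefficient,
\[
\|\Psi\|_{U^m}^{2^m}=\int_{(\T^2)^m}\oint\Delta_{\mathbf h}\Psi\,d\theta\,d\mathbf h,\qquad\|\Psi\|_*=\sup_n|\widehat\Psi(n)|.
\]
The next lemma is a form of the generalised von Neumann inequality \cite{Go,GT}.

\begin{lem}\label{vN}
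Let $J$ be a non-empty set of columns, let $j\notin J$, and suppose $|B_i|\le1$. Put $I=\oint\Psi(\gamma_j)\prod_{i\in J}B_i(\gamma_i)$. Then $|I|\le\|\Psi\|_{U^{|J|}}$. If $|J|\le k(r-1)+2(l-1)$, then also
\[
|I|^{2^k}\le\int_{G^k}\|\Delta_{\mathbf h}\Psi\|_*\,d\mathbf h.
\]
\end{lem}
\begin{proof}
Given at most $l-1$ columns in $J$, high non-singularity provides a subtorus $H$ on which their forms $\gamma_i$ vanish and for which $\gamma_j(H)=\T^2$. Given at most $r-1$ columns, it provides such an $H$ with $\gamma_j(H)=G$. If $B$ is $H$-invariant and $|B|\le1$, Cauchy's inequality gives $|\oint BQ|^2\le\int_H\oint\Delta_hQ\,d\alpha\,dh$. This removes the given columns, replaces $\Psi$ by $\Delta_{\gamma_j(h)}\Psi$, and preserves the shape of the other factors. Removing the columns one at a time proves the first claim.

For the second, remove $k$ groups of at most $r-1$ columns. We are left with integrals $\oint(\Delta_{\mathbf h}\Psi)(\gamma_j)BB'$, where $B$ and $B'$ are bounded by $1$ and invariant under subtori $H$ and $H'$ that $\gamma_j$ maps onto $\T^2$. Average over translations by $H$ and $H'$. For fixed $\alpha$ the average has the form
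\[
\int_{\T^2}\int_{\T^2}(\Delta_{\mathbf h}\Psi)(\gamma_j(\alpha)+t+t')\,b(t)b'(t')\,dt\,dt'
\]
with $|b|,|b'|\le1$. By Parseval's identity its modulus is at most $\|\Delta_{\mathbf h}\Psi\|_*$.
\end{proof}

\begin{lem}\label{pseudo}
Put $\Psi_w=|\phi|^w-\oint|\phi|^w$. For $(w,k)=(4,1)$ and $(w,k)=(2,2)$,
\[
\int_{G^k}\|\Delta_{\mathbf h}\Psi_w\|_*\,d\mathbf h\ll P^{-1/13}.
\]
\end{lem}
\begin{proof}
Each coset $\Lambda$ of the annihilator of $G$ in $\Z^2$ lies on a line parallel to an axis. Hence $\sum_{n\in\Lambda}c_2(n)\ll1$, and $\sum_{n\in\Lambda}c_4(n)\ll P^\eps$ by Hua's lemma. Also, the Hausdorff--Young inequality gives $\sum c_8(m)^5\le(\oint|\phi|^{10})^4\ll P^\eps$.

Suppose that $|\widehat\Psi|\le c_4$. Then
\[
d_h(m):=\widehat{\Delta_h\Psi}(m)=\sum_n\widehat\Psi(n)\overline{\widehat\Psi(n-m)}e(n\cdot h)
\]
satisfies $|d_h(m)|\le c_8(m)$ and
\[
\int_G|d_h(m)|^2dh=\sum_\Lambda\Big|\sum_{n\in\Lambda}\widehat\Psi(n)\overline{\widehat\Psi(n-m)}\Big|^2\ll P^\eps\|\Psi\|_*c_8(m).
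\]
It follows that
\begin{equation}\label{sixth}
\int_G\|\Delta_h\Psi\|_*^6\,dh\le\sum_mc_8(m)^4\int_G|d_h(m)|^2dh\ll P^\eps\|\Psi\|_*.
\end{equation}
By Lemma \ref{coef}, the choice $\Psi=\Psi_4$ settles the first case.

For the second, take $\Psi=\Delta_{h_1}\Psi_2$. Again $|\widehat\Psi|\le c_4$, so $\|\Psi\|_*\ll P^{\eps-1}+|\widehat\Psi(0)|$. Moreover, Lemma \ref{coef} gives
\[
\int_G|\widehat\Psi(0)|^2dh_1=\sum_\Lambda\Big(\sum_{n\in\Lambda\setminus\{0\}}c_2(n)^2\Big)^2\ll P^{-1}\sum_nc_2(n)^2\ll P^{-1}.
\]
So the mean of \eqref{sixth} over $h_1$ is $O(P^{\eps-1/2})$, and H\"older's inequality completes the proof.
\end{proof}

\begin{prop}\label{UI}
If $\eta$ is small enough in terms of $r$, then
\[
\int_{\fr K}\prod_{j\le 2K}(1+|\phi_j|)^{1+1/K}\ll1.
\]
\end{prop}
\begin{proof}
Let $n=2r+2l-3\le2K$, and put
\[
w_j=6\quad(j\le l),\qquad w_j=4\quad(l<j\le r+2l-2),\qquad w_j=2\quad(r+2l-2<j\le n).
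\]
Since $l\ge2$, the sum of these weights is
\[
W=6r+10l-10\ge6r+4l+2\ge2K+2.
\]
Let $\tau=(1+|\phi|)1_{|\phi|\le P^\eta}$ and $I_j=\oint\prod_{i\le j}\tau(\gamma_i)^{w_i}$. By \eqref{cyc} and H\"older's inequality, it suffices to show that $I_n\ll1$ for every ordering of the columns.

We have $I_l\ll1$ by \eqref{normal} and \eqref{six}. For $j>l$ we use $\tau^{w_j}\le O(1)+8\Psi_{w_j}$. The second part of Lemma \ref{vN} applies to $J=\{1,\dots,j-1\}$, with $k=1$ if $w_j=4$ and $k=2$ if $w_j=2$. Since $\tau\le2P^\eta$, Lemma \ref{pseudo} gives $I_j\ll I_{j-1}+P^{W\eta-1/52}$. So any $\eta\le1/(52W)$ will do.
\end{proof}

\section{Uniformity of the Weyl sum}\label{unif}
After rescaling, the frequencies of $\phi$ lie on the image $\mathcal C\subseteq\T^2$ of the arc $\{(t^3,t^2):|t|\le1\}$. By \eqref{quartic}, which also holds for real variables, $\mathcal C$ meets each of its non-zero translates in a finite set. We use this to show that $\phi$ is close to a function of small Gowers norm.

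We first recall what we need from ergodic theory. Let $(T^n)_{n\in\Z^2}$ be a measure-preserving action on a standard probability space $(\Omega,\PP)$, and write $\Delta_ng=(g\circ T^n)\overline g$. The spectral measure $\sigma$ of $g\in L^2$ is defined by $\int\Delta_ng\,d\PP=\int_{\T^2}e(n\cdot t)\,d\sigma(t)$. For bounded $g$ and $\mathbf L\in\mathbb N^m$, let $U_{\mathbf L}(g;\PP)$ be the average of
\[
\int\Delta_{n_1-n_1'}\cdots\Delta_{n_m-n_m'}g\,d\PP
\]
over $n_i,n_i'\in\{1,\dots,L_i\}^2$. The Host--Kra seminorm \cite{HK} is given by the iterated limit
\[
\hk g_{m,\PP}^{2^m}=\lim_{L_1\to\infty}\cdots\lim_{L_m\to\infty}U_{\mathbf L}(g;\PP).
\]
It is at most the $L^{2^m}$-norm. By bounded convergence, its $2^m$-th power is the mean of the corresponding quantities over the ergodic components.

For an ergodic action and $m\ge2$, the structure theorem provides a factor $\mathcal Z$ that is an inverse limit of nilsystems, such that $\hk g_{m,\PP}=0$ whenever $g$ is bounded and $\mathbb E(g|\mathcal Z)=0$. It is due to Host and Kra \cite{HK} for $\Z$. For $\Z^2$ see Griesmer \cite{Gr} or Candela and Szegedy \cite[Theorem 1.2]{CS}. Here a \emph{nilsystem} is a quotient $\mathcal G/\Gamma$ of a nilpotent Lie group by a discrete cocompact subgroup, on which $\Z^2$ acts through commuting elements $a_1,a_2\in\mathcal G$.

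The next lemma adapts the commutator argument behind the theorems of Green and Parry on the Lebesgue spectrum of nilsystems (see \cite{ARS,Pa}).

\begin{lem}\label{nil}
Let $\varphi$ be an $L^2$-function on an ergodic nilsystem. If its spectral measure has no atoms and is carried by $\mathcal C$, then $\varphi=0$.
\end{lem}
\begin{proof}
By ergodicity, the open subgroup generated by $a_1$, $a_2$ and the identity component $\mathcal G^0$ acts transitively, so we may assume that it equals $\mathcal G$. Put $N_1=\mathcal G^0$ and $N_{j+1}=[\mathcal G,N_j]$. These groups are connected. As $\mathcal G/N_2$ is abelian, for $j\ge2$ they form the lower central series. Hence each $N_j$ is closed and $N_j\cap\Gamma$ is cocompact in $N_j$ (see \cite[Chapter 10]{HKb}).

We use induction on the nilpotency class $k$ of $\mathcal G$. If $k\le1$, all spectral measures are atomic and there is nothing to prove. Let $k\ge2$ and $N=N_{k-1}$. Decompose $\varphi=\sum\varphi_\chi$ according to the characters $\chi$ of the compact group $N_k/(N_k\cap\Gamma)$. Since $N_k$ is central, each $\varphi_\chi$ satisfies the hypothesis of the lemma. The component with $\chi=1$ lives on $\mathcal G/N_k\Gamma$ and vanishes by induction.

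Let $\chi\ne1$. Then $\beta(g,u)=\chi([g,u])$ is a continuous character in each of $g\in\mathcal G$ and $u\in N$. We claim that $\beta(a_1,\cdot)$ and $\beta(a_2,\cdot)$ are not both trivial. Suppose they are. For $u\in N\cap\Gamma$, the character $\beta(\cdot,u)$ is then an invariant function on $\mathcal G/\Gamma$, so it equals $1$ by ergodicity. Thus each $\beta(g,\cdot)$ is a function on the compact space $N/(N\cap\Gamma)$. Distinct characters are orthogonal there, so by continuity $\beta(g,\cdot)=1$ for $g\in\mathcal G^0$. Hence $\beta=1$ identically, and $\chi$ is trivial on $[\mathcal G,N]=N_k$. This contradiction proves the claim.

As $N$ is connected, there are therefore $u\in N$ arbitrarily close to the identity with $(\beta(a_1,u),\beta(a_2,u))\ne(1,1)$. For such $u$, the spectral measure of $x\mapsto\varphi_\chi(ux)$ is a non-zero translate of that of $\varphi_\chi$. The two measures have no atoms and are carried by sets with finite intersection, so they are mutually singular. The two functions are thus orthogonal. Letting $u$ tend to the identity gives $\varphi_\chi=0$.
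\end{proof}

\begin{prop}\label{gowers}
Let $m\ge2$ and $\xi>0$. For all large $P$ there is a bounded function $g_P$ on $\T^2$ with $\|\phi-g_P\|_1\le\xi$ and $\|g_P\|_{U^m}\le\xi$.
\end{prop}
\begin{proof}
We use a correspondence argument in the manner of Furstenberg. Suppose that the statement fails along a sequence $P\to\infty$.

\emph{The limit system.} Let $\Omega=\mathbb C^{\Z^2}$ with the shift action, and let $\varphi(\omega)=\omega_0$. For $n=(n_3,n_2)$ put $\iota n=(n_3P^{-3},n_2P^{-2})$. Let $\PP_P$ be the image of Haar measure under
\[
\pi_P:\T^2\to\Omega,\qquad\pi_P(\theta)=(\phi(\theta+\iota n))_{n\in\Z^2}.
\]
These measures are shift-invariant, and by \eqref{six} the coordinates have bounded sixth moments. Along a subsequence, therefore, $\PP_P$ converges weakly to an invariant measure $\PP$, and moments of order at most $4$ converge.

Under $\PP_P$, the spectral measure of $\varphi$ is the measure $\sigma_P$ that assigns mass $1/P$ to $((x/P)^3,(x/P)^2)$ for each $|x|\le P$. It converges to a measure $\sigma$ on $\mathcal C$ without atoms. Fix $n$. The Fourier coefficient of $\Delta_{\iota n}\phi$ at $n'\ne0$ has squared modulus at most $c_2(n')^2\le4c_2(n')/P$. So under $\PP_P$ the spectral measure of $\Delta_n\varphi$ minus its mean is at most $4\sigma_P*\widetilde\sigma_P$, where the tilde denotes reflection. Under $\PP$ it is thus at most $4\sigma*\widetilde\sigma$, and has no atom at $0$. By the mean ergodic theorem, $\Delta_n\varphi$ has the same mean on almost every ergodic component $\PP'$ of $\PP$. Since $n$ was arbitrary, $\varphi$ has spectral measure $\sigma$ on almost every $\PP'$.

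\emph{Approximation in the limit.} Fix such a component. Conditional expectation onto a factor is a projection commuting with the action, so it can only decrease spectral measures. Lemma \ref{nil} therefore gives $\mathbb E(\varphi|\mathcal Z)=0$. If $\varphi'$ is a bounded function close to $\varphi$ in $L^2(\PP')$, then $\varphi'-\mathbb E(\varphi'|\mathcal Z)$ is bounded, is close to $\varphi$, and has seminorm zero.

Now fix a sequence of bounded continuous functions that is dense in $L^{2^m}$ for every Borel probability measure on $\Omega$. For almost every $\PP'$, some member $g$ satisfies $\|\varphi-g\|_{L^1(\PP')}<\xi/2$ and $\hk g_{m,\PP'}<\xi/2$. The index of the first such member partitions $\Omega$ into countably many invariant sets. Use that member on finitely many of these sets, and zero on the rest. If enough sets are kept, we obtain a bounded $g$ with
\[
\|\varphi-g\|_{L^1(\PP)}<\xi,\qquad\hk g_{m,\PP}<\xi.
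\]
After approximation in $L^{2^m}(\PP)$, we may take $g$ continuous as well. Choose $\mathbf L$ with $U_{\mathbf L}(g;\PP)<\xi^{2^m}$.

\emph{Return to the torus.} Put $g_P=g\circ\pi_P$. For large $P$ in the subsequence, weak convergence and \eqref{six} give $\|\phi-g_P\|_1<\xi$ and $U_{\mathbf L}(g;\PP_P)<\xi^{2^m}$. For any bounded $Q$ on $\T^2$ we have $\oint\Delta_hQ=\sum_k|\widehat Q(k)|^2e(k\cdot h)$. The mean of this over $h=\iota(n-n')$, with $n,n'\in\{1,\dots,L\}^2$, is at least $|\widehat Q(0)|^2$, which is its mean over $h\in\T^2$. Applying this to each of the $m$ differences in turn gives $\|g_P\|_{U^m}^{2^m}\le U_{\mathbf L}(g;\PP_P)$. This contradicts the choice of the sequence.
\end{proof}

\begin{prop}\label{cancel}
If $\eta$ is small enough in terms of $r$, then $\int_{\fr K}\phi_1\cdots\phi_{s}=o(1)$.
\end{prop}
\begin{proof}
Fix $M\ge1$ and suppose $P^\eta>M$. Put $B=\phi1_{|\phi|\le M}$ and $Q=\phi_1\prod_{j\ge2}B(\gamma_j)$. By Proposition \ref{UI},
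\[
\int_{\fr K}|\phi_1\cdots\phi_s-Q|\ll M^{-1/K}.
\]
Outside $\fr K$, the function $Q$ vanishes unless $|\phi_1|>P^\eta$, so its integral there is $O(M^sP^{-\eta})$. Finally, Proposition \ref{gowers} with $m=s-1$ and the first part of Lemma \ref{vN} give $|\oint Q|\le2\xi M^s$ for large $P$. Let $P\to\infty$, then $\xi\to0$, and then $M\to\infty$.
\end{proof}

\section{The Hardy--Littlewood method}
We now prove Theorems \ref{main} and \ref{power}. The case $r=1$ of the latter is in \cite{W15}, so let $r\ge2$ and $s\ge2K$. Put $w=r_2+r_3$ and $X=P^{1/(6w)}$. For $Q\le X$, let $\fr N(Q)$ be the union of the disjoint boxes
\[
\alpha_{k,i}=a_{k,i}/q+P^{-k}\beta_{k,i},\qquad|\beta_{k,i}|\le Q,
\]
with $1\le a_{k,i}\le q\le Q$ and $(q,\mathbf a)=1$. Write $\fr N=\fr N(X)$. Fix $\eta\le1/(48rw)$, small enough for Proposition \ref{cancel} if $l\ge2$.

By the inverse form of Weyl's inequality \cite[Theorem 5.1]{Ba}, if $|f(\theta)|\ge P^{1-\eta}$ then some $q\ll P^{3\eta+\eps}$ satisfies $\|q\theta_k\|\ll P^{3\eta+\eps-k}$ for $k=2,3$. Applying this to $r$ columns and solving for $\alpha$, we find that
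\begin{equation}\label{weyl}
\min_{j\le r}|f_j|\ge P^{1-\eta}\quad\Longrightarrow\quad\alpha\in\fr N(P^{4r\eta})\subseteq\fr N(X^{1/2}).
\end{equation}
In particular $\fr L\subseteq\fr N(X^{1/2})$. Also $\meas\fr N\ll X^{2w+1}P^{-K}$, whence
\begin{equation}\label{NK}
\int_{\fr N\cap\fr K}\prod_{j\le2K}|\phi_j|\ll P^{2K\eta+1/2-K}\ll P^{-1}.
\end{equation}

Consider first the minor arcs. If $s>2K$, then by \eqref{weyl} some $|f_j|$ is less than $P^{1-\eta}$ at each point outside $\fr N$. Applying \eqref{crit} to $2K$ of the other factors, we see that the complement of $\fr N$ contributes $O(P^{s-K-\eta+\eps})$ to $N(P)$. If $s=2K$ and $l\ge2$, then Propositions \ref{mid} and \ref{cancel} and \eqref{NK} show that it contributes
\[
P^K\Big(\int_{\fr K}\phi_1\cdots\phi_s+O(P^{-\delta})\Big)=o(P^{s-K}).
\]

We turn to the major arcs. Put
\[
S_j(q,\mathbf a)=\frac1q\sum_{x=1}^qe\Big(\frac{\gamma_j(\mathbf a)\cdot(x^3,x^2)}q\Big),\qquad v_j(\beta)=\int_{-1}^1e\big(\gamma_j(\beta)\cdot(t^3,t^2)\big)\,dt.
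\]
On $\fr N$ we have $f_j=PS_jv_j+O(X^2)$ by \cite[Theorem 7.2]{V}. Since $X^{2w+3}\le P^{1/2}$, it follows that
\begin{equation}\label{major}
P^{K-s}\int_{\fr N}\prod_{j\le s}f_j=\Big(\sum_{q\le X}\sum_{(q,\mathbf a)=1}\prod_{j\le s}S_j\Big)\int_{[-X,X]^w}\prod_{j\le s}v_j\,d\beta+O(P^{-1/2}).
\end{equation}
By \cite[Theorem 7.3]{V} we have $v_j\ll(1+|\gamma_{3,j}(\beta)|+|\gamma_{2,j}(\beta)|)^{-1/3}$. Apply \eqref{cyc} to the first $2K$ columns, with weights $2\kappa_j$ for $j\le r$. This gives
\[
\prod_{j\le s}|v_j|\ll\sum_\pi\prod_{k\in\{2,3\}}\prod_{j\le r_k}(1+|\gamma_{k,\pi(j)}(\beta)|)^{-4/3}.
\]
So the singular integral converges absolutely, with tail $O(X^{-1/3})$.

The singular series is controlled by Proposition \ref{mid}. Put
\[
A^*(q)=\sum_{(q,\mathbf a)=1}\prod_{j\le2K}|S_j(q,\mathbf a)|.
\]
The boxes with $X^{1/2}<q\le X$ do not meet $\fr L$, and all $|v_j|\ge1$ in a fixed neighbourhood of $\beta=0$. Integrating $\prod_{j\le2K}|\phi_j|$ over these neighbourhoods, and using Proposition \ref{mid} and \eqref{NK}, we obtain
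\[
\sum_{X^{1/2}<q\le X}A^*(q)\ll\int_{\fr N\setminus\fr L}\prod_{j\le2K}|\phi_j|+P^{-1/2}\ll P^{-\delta}.
\]
This holds for every large $P$, and $A^*(q)$ does not depend on $P$. Hence $\sum_{q>X}A^*(q)\ll X^{-\delta}$, and the singular series converges absolutely.

The right hand side of \eqref{major} is therefore $c+O(P^{-\delta})$, where $c=\chi_\infty\prod_p\chi_p$ is the usual product of local densities. Given absolute convergence, it is standard that $c\ge0$, and that $c>0$ when there are non-singular solutions in every completion of $\mathbb Q$ (see \cite[\S4]{Br}). Together with the minor arc estimates, this proves Theorems \ref{main} and \ref{power}.

\end{document}
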